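\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,algorithm,algorithmic,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{clm}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{The Approximability of Selecting a Maximum Volume Sub-matrix,\\ to Second Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
MAX-VOL asks for $k$ columns of a matrix that span a parallelepiped of largest volume. It is known to be NP-hard to approximate within $2^{-ck}$ for a small $c>0$, and to be approximable within $e^{-k/2}$. We prove that the best ratio achievable in randomized polynomial time is
$$\exp\big(-k/2+\widetilde\Theta(\sqrt k)\big),$$
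unless 3SAT with $N$ clauses can be solved in randomized time $2^{O(N^{0.7})}$. This determines the leading term of the exponent exactly, and the second term up to powers of $\log k$. The algorithmic half is unconditional.
\end{abstract}

\section{Introduction}
A large data matrix is often summarized by a few of its own columns. Unlike singular vectors, columns keep the meaning of the original data. For the summary to be numerically useful, the columns should be long and far from linearly dependent. Their volume measures both qualities at once.

\begin{defn}\cite{CM09}
An instance of MAX-VOL consists of an integer $k$ and a matrix $A\in\R^{m\times n}$ with rational entries and rank at least $k$. The task is to choose $k$ columns of largest $k$-dimensional volume. An algorithm approximates MAX-VOL within $\rho\le1$ if its volume is at least $\rho$ times the optimum.
\end{defn}

\c{C}ivril and Magdon-Ismail showed that an exponential loss is unavoidable, and Nikolov showed that an exponential loss suffices.

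\begin{thm}\cite{CM13}\label{old}
For some constants $\delta<1$ and $c>0$, it is NP-hard to approximate MAX-VOL with $k=\delta n$ within $2^{-ck}$.
\end{thm}

\begin{thm}\cite{Nik}
MAX-VOL can be approximated in polynomial time within $(k!/(2k^k))^{1/2}=\exp(-k/2+O(\log k))$.
\end{thm}

The constant in Theorem \ref{old} comes from parallel repetition and is tiny. Nikolov conjectured that his exponent is the right one. We confirm the constant $1/2$ under an assumption on the running time of 3SAT, and we also find the next term of the exponent.

\begin{thm}\label{hard}
There is a constant $c_1$ such that no randomized polynomial time algorithm approximates MAX-VOL within
$$\exp\big(-k/2+\sqrt k\,\ln^{c_1}k\big)$$
for all large $k$, even when $m=k$, unless 3SAT with $N$ clauses can be solved in randomized time $2^{O(N^{0.7})}$.
\end{thm}

\begin{thm}\label{alg}
There are a constant $c_2$ and a randomized polynomial time algorithm which, for all large $k$ and all $m,n$, approximates MAX-VOL with high probability within
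$$\exp\big(-k/2+\sqrt k/\ln^{c_2}k\big).$$
\end{thm}

The assumption in Theorem \ref{hard} is stronger than $P\ne NP$. It is not the Exponential Time Hypothesis, a refutation of which was recently announced (see \cite{MIT}). To violate our assumption one needs a polynomial saving in the exponent, and we know of no algorithm with such a saving.

\subsection{Preliminaries and Notation}
We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $z_+=\max(z,0)$. The volume of a list of vectors is the product of the distances from each vector to the span of its predecessors. For $s\le d$ let $\phi(s,d)=-\sum_{j=0}^{s-1}\ln(1-j/d)$. Then $s$ independent uniform unit vectors in $\R^d$ have expected squared volume $e^{-\phi(s,d)}$, and $\phi(k,k)=\ln(k^k/k!)=k-O(\log k)$. We have
\begin{equation}\label{phi}
\frac{s(s-1)}{2d}\le\phi(s,d)\le\frac{s^2}{2d}\Big(1+\frac sd\Big)\le\frac{s^2}{d},
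\qquad \phi(s,d)\le\sum_{t=0}^{s-1}\frac{s-t}{d-t}.
\end{equation}
The first chain follows from the power series of the logarithm. The last bound follows from $\phi(s,d)=\sum_{t<s-1}(s-1-t)\ln\frac{d-t}{d-t-1}$. For a set $C$ of $s$ unit vectors in $\R^d$, define its \emph{loss} and its \emph{advantage} over random vectors by
$$\ell(C)=-\ln\Vol(C)^2\ge0,\qquad F(C)=\phi(s,d)-\ell(C).$$

Given vectors $u_1,\dots,u_s$ and $J\subseteq[s]$, let $\Pi_J$ project onto the orthogonal complement of $\{u_i:i\in J\}$. Let $\E_t$ denote the average over all $J$ of size $t$.

\begin{lem}[Averaging Lemma]\label{avg}
Let $u_1,\dots,u_s$ be linearly independent, with volume $V$. For $i\notin J$ put $\hat u_i=\Pi_Ju_i/\|\Pi_Ju_i\|$. Let $\Phi_J$ be the sum of $\langle\hat u_i,\hat u_j\rangle^2$ over ordered pairs $i\ne j$ outside $J$. Then
\begin{enumerate}
\item[(a)] $\ln V^2\le\sum_{t<s}\ln\big(\frac1{s-t}\E_t\sum_{i\notin J}\|\Pi_Ju_i\|^2\big)$;
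\item[(b)] if the $u_i$ are unit vectors, $\ln V^2\le-\sum_{t<s}\frac1{s-t}\E_t\Phi_J$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\kappa_t$ be the average of $\ln\|\Pi_Ju_i\|^2$ over $|J|=t$ and $i\notin J$. Averaging over all orders gives $\ln V^2=\sum_{t<s}\kappa_t$, so (a) is Jensen's inequality. In (b), $\kappa_0=0$ and $\|\Pi_{J\cup\{i\}}u_j\|^2=\|\Pi_Ju_j\|^2(1-\langle\hat u_i,\hat u_j\rangle^2)$. Hence $\kappa_{t+1}\le\kappa_t-\E_t\Phi_J/((s-t)(s-t-1))$. This decrement occurs in $s-t-1$ terms of the sum.
\end{proof}

A centered Gaussian vector $g$ with covariance $\Lambda$ satisfies, for all $\tau>0$ \cite{LM},
\begin{equation}\label{gauss}
\Pr\big[\|g\|^2<\tr\Lambda-2\|\Lambda\|_F\sqrt\tau\big]\le e^{-\tau},\qquad
\Pr\big[\|g\|>\sqrt{\tr\Lambda}+\sqrt{2\|\Lambda\|\tau}\big]\le e^{-\tau}.
\end{equation}

\subsection{Related Work}
Koutis \cite{Kou} proved exponential inapproximability for the largest simplex in a V-polytope. Di Summa, Eisenbrand, Faenza and Moldenhauer \cite{DEFM} did so in the full-dimensional case $m=k$, and Ohsaka \cite{Ohs} for the version without a cardinality constraint. Recent work on matroid constraints \cite{BX,SV} still quotes hardness with an unspecified base, together with Nikolov's algorithm, as the known bounds for MAX-VOL.

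We need Nikolov's result in the following form. A \emph{design} gives the columns $v_i$ weights $z_i\ge0$ with sum $k$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $M=\sum z_iv_iv_i^T$, and let $e_k$ be the $k$th elementary symmetric polynomial.

\begin{thm}\cite{Nik}\label{nik}
Each of the following can be done in polynomial time.
\begin{enumerate}
\item[(a)] Given a design, find $k$ columns of squared volume at least $(k!/k^k)\,e_k(\lambda_1,\lambda_2,\dots)$.
\item[(b)] Find a design such that the optimum squared volume is at most $2\prod_{i\le k}\max(\lambda_i,\nu)$, where $\nu>0$ solves $\sum_i\min(1,\lambda_i/\nu)=k$.
\item[(c)] If $m=k$, maximize $\ln\det M$ up to any inverse polynomial error.
\end{enumerate}
\end{thm}

Several of our ingredients are borrowed. Reserving a block of coordinates for each edge, with a codeword on one side and a complemented codeword on the other, is from \cite{CM13}. Dense constraint systems with very small soundness were obtained through subexponential reductions by Dinur and Manurangsi \cite{DM}. We use vector-valued polynomial encodings as in \cite{GLRSW}, a divisibility test as in \cite{BS}, and the near-transitivity argument of Raz and Safra \cite{RS}. Lemma \ref{inj} is a variant of a result of Kalev and Ta-Shma \cite{KT}, proved by their method. The algorithm isolates a low-degree term through an extremal inequality for polynomials, an idea used for constraint satisfaction in \cite{Barak}.

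\section{A Dense Label-Cover Problem}
Let $\varphi$ be a 3CNF formula with $N$ clauses, where $N$ is large. At the cost of a constant factor in $N$, each clause has three distinct variables and each variable occurs at most five times \cite{Feige}. Put
$$L=\lceil N^{0.01}\rceil,\quad T=\lceil N^{0.33}\rceil,\quad D=5T,\quad r=N^{10},\quad b=\lceil3L\log_2r\rceil,$$
and let $\F$ be a prime field with $r<|\F|\le2r$. We encode $\varphi$ as a labeling problem on the complete graph with vertex set $[r]\subset\F$.

Color the variables at random with colors in $[T]$. The \emph{type} of a clause is the multiset of its three colors. The clauses split into $O(1)$ families of variable-disjoint clauses. So by the Chernoff bound, with probability $1-o(1)$ each type has $O(N^{0.01})$ clauses, which we assume. The values of the variables in the clauses of type $\{t_1,t_2,t_3\}$ can then be recorded in a vector $a(t_1,t_2,t_3)\in\F^w$, with $w=O(N^{0.01})$. This table is symmetric in its arguments.

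Call the plane $a(t,\cdot,\cdot)$ \emph{valid} if its entries are Boolean, they satisfy the clauses recorded there, and entries for the same variable agree. Plane $t$ contains every occurrence of a variable of color $t$. So $\varphi$ is satisfiable if and only if some symmetric table has only valid planes. Validity is expressed by $3T^2w$ equations of degree at most three. Interpolating their coefficients gives a polynomial map $Q(X,\cdot)$, of degree less than $T$ in $X$, such that $Q(t,\cdot)=0$ expresses the validity of plane $t$.

Let $f=(a,a')$ be a polynomial in $X,Y,Z$, of degree less than $D$ in each, with coefficients in $\F^w\times\F^{3w}$. Let $g_f(X)\in\F[X]^{3T^2w}$ list the coefficients of $Y^eZ^{e'}$ in $a'$ for $3T\le e<4T\le e'<5T$. Define
$$R_f(X)=Q\big(X,(a(X,t,t'))_{t,t'\in[T]}\big)-g_f(X)\prod_{t\in[T]}(X-t).$$
Its degree is less than $4D$, and $R_f(i)$ depends only on $f(i,\cdot,\cdot)$.

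The formula is satisfiable if and only if $R_f=0$ for some symmetric $f$. For one direction, substitute $X=t\in[T]$. For the other, interpolate a valid table with degree less than $T$ in each variable. The first term of $R_f$ is then $g(X)\prod(X-t)$ with $\deg g<3T$. To obtain $g_f=g$, let $a'$ be the sum of $\sum_{e,e'}g_{e,e'}(X)Y^eZ^{e'}$ over the six permutations of the variables.

The label set $\Sigma_i$ of vertex $i$ consists of the polynomials $x(X,Y,Z)$ with coefficients in $\F^{4w}$ such that
\begin{itemize}
\item $x$ has degree less than $b$ in $X$;
\item $x$ is symmetric in $Y,Z$, of degree less than $D$ in each;
\item $R_x(i)=0$.
\end{itemize}
Let $\Sigma$ be the disjoint union of the $\Sigma_i$. Then $\ln|\Sigma|=O(N^{0.68}\log^2N)$.

Introduce a variable $X_i$ for each vertex. For $x\in\Sigma_i$ and $j\ne i$, let $x[j]$ be the remainder of $x(X_i,X_j,Z)$ modulo $(X_j-j)^b$. Labels $x\in\Sigma_i$ and $y\in\Sigma_j$ are \emph{consistent} if $i\ne j$ and $x[j]=y[i]$. For a third vertex $l$, let $x[j,l]$ be the remainder of $x(X_i,X_j,X_l)$ modulo $(X_j-j)^b$ and $(X_l-l)^b$. Then $x[j,l]=x[l,j]$, and consistent labels satisfy $x[j,l]=y[i,l]$.

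\begin{thm}\label{lc}
If $\varphi$ is satisfiable, there are $r$ pairwise consistent labels. Suppose that it is not, and let $p$ be a distribution on $\Sigma$ with $p(\Sigma_i)\le1/(12D)$ for all $i$. Then two independent samples from $p$ are consistent with probability at most $0.9$.
\end{thm}

\begin{proof}
For the first statement, take a symmetric $f$ with $R_f=0$ and label $i$ by $f\bmod(X-i)^b$.

Next we show that pairwise consistent labels $x_i$ on a set $I$ of $4D$ vertices make $\varphi$ satisfiable. Put $f_i=x_i(i,\cdot,\cdot)$, so that $f_i(j,Z)=f_j(i,Z)$. Choose $I_0\subset I$ of size $D$ and interpolate $f$ with $f(i,\cdot,\cdot)=f_i$ for $i\in I_0$. It is symmetric on $I_0^3$, hence symmetric. For $j\in I$ and $i\in I_0$ we have $f(j,i,Z)=f_i(j,Z)=f_j(i,Z)$, so $f(j,\cdot,\cdot)=f_j$. Thus $R_f$ has $4D$ roots and is zero.

Now suppose that the consistency probability exceeds $0.9$. Consider the labels that are consistent with a sample with probability at least $2/3$. They have mass at least $0.7$, so they belong to more than $4D$ vertices. Any two of them, $x\in\Sigma_i$ and $y\in\Sigma_j$ with $i\ne j$, are both consistent with a set of labels of mass at least $1/3$. If $z\in\Sigma_l$ is in this set, then $x[j,l]=z[i,j]=y[i,l]$, so $x[j]-y[i]$ vanishes at $Z=l$. There are at least $4D$ such $l$, so $x$ and $y$ are consistent. By the previous paragraph, $\varphi$ is satisfiable.
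\end{proof}

A set of columns may use very many labels of one vertex. The next lemma shows that most restrictions still tell these labels apart.

\begin{lem}\label{inj}
Let $\mathcal X$ be a set of at most $r^{2L}$ univariate polynomials of degree less than $D$, with coefficients in a finite-dimensional space over $\F$. There are sets $B(f)\subset\F$ of size at most $bD$ such that distinct $f,g\in\mathcal X$ differ modulo $(X-j)^b$ whenever $j\notin B(f)\cup B(g)$.
\end{lem}

\begin{proof}
Identify the coefficient space with an extension field of $\F$. For a multilinear polynomial $P(Y_0,\dots,Y_{b-1})$ write $P[f]=P(f,f',\dots,f^{(b-1)})$; this has degree less than $bD$. Since $2^b>r^{2L}bD$, some nonzero $P_0$ has $P_0[f]=0$ for all $f\in\mathcal X$. Let $P_{\nu+1}$ be the derivative of $P_\nu$ with respect to the last variable that occurs in it. The sequence ends in a nonzero constant. Let $\nu(f)$ be the least $\nu$ with $P_{\nu+1}[f]\ne0$, and let $B(f)$ be the set of roots in $\F$ of this polynomial.

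Suppose $f\equiv g$ modulo $(X-j)^b$, with $j\notin B(f)\cup B(g)$. Every $P_\nu[f]$ agrees with $P_\nu[g]$ at $j$, so $\nu(f)=\nu(g)=\nu$. Write $P_\nu=Y_uP_{\nu+1}+P'$, where $P_{\nu+1}$ and $P'$ involve only $Y_0,\dots,Y_{u-1}$. If $f\ne g$, then $f-g$ vanishes at $j$ to some exact order $e$ with $u<e<D$. Hence
$$0=P_\nu[f]-P_\nu[g]\equiv(f-g)^{(u)}P_{\nu+1}[f]\pmod{(X-j)^{e-u+1}}.$$
The characteristic exceeds $D$, so the right side vanishes to order exactly $e-u$. This is a contradiction.
\end{proof}

For a distribution $p$ on $\Sigma$, let $p_{ij}(\omega)$ be the mass of the labels $x\in\Sigma_i$ with $x[j]=\omega$. Put $\delta_{ij}=p_{ij}-p_{ji}$ and $\mathcal D(p)=\sum_{i<j}\|\delta_{ij}\|^2$.

\begin{thm}\label{weighted}
If $\varphi$ is unsatisfiable and $p$ is supported on at most $r^{2L}$ labels, then for every $\theta>0$,
$$r\sum_xp_x\min(p_x,\theta)=O\big(\mathcal D(p)+bD\theta\big).$$
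\end{thm}

\begin{proof}
All labels in this proof lie in the support of $p$. Apply Lemma \ref{inj} to the labels of each vertex, as polynomials in $Y$, to get sets $B(x)$. For each $i\ne j$, apply it to the polynomials $x[j]$ with $x\in\Sigma_i$, in the variable $Z$, to get sets $B(x[j])$. For $x\in\Sigma_i$, call $(x,j,l)$ \emph{good} if $i,j,l$ are distinct, $j\notin B(x)$ and $l\notin B(x[j])$. For each $x$, all but an $o(1)$ fraction of the pairs $(j,l)$ are good. Two labels of one vertex that are good at $(j,l)$ and have the same restriction $[j,l]$ are equal.

For $x\in\Sigma_i$ and $j\notin B(x)\cup\{i\}$, let $x^j$ be the label $y\in\Sigma_j$ consistent with $x$ and having $i\notin B(y)$, if there is one. It is unique, and $(x^j)^i=x$. We claim that for every nonempty set $\mathcal Y$ of labels,
\begin{equation}\label{expand}
\#\{(x,j)\in\mathcal Y\times[r]:\ x^j\text{ is undefined or outside }\mathcal Y\}\ge r|\mathcal Y|/50.
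\end{equation}
Suppose not. Choose $(x,j,l)\in\mathcal Y\times[r]^2$ uniformly, let $i$ be the vertex of $x$, and put $y=x^j$, $z=x^l$ and $z'=y^l$. The maps taking $(x,j,l)$ to $(y,i,l)$, to $(z,i,j)$ and to $(z',i,j)$ are injective where defined. So with probability at least $1-3/50-o(1)$, the labels $y,z,z'$ exist and lie in $\mathcal Y$, and both $(z,i,j)$ and $(z',i,j)$ are good. In that event
$$z[i,j]=x[j,l]=y[i,l]=z'[i,j],$$
so $z=z'$, and $x^j$ is consistent with $x^l$. For some fixed $x$ this happens for at least $0.93r^2$ pairs $(j,l)$. The uniform distribution on the labels $x^j$ then contradicts Theorem \ref{lc}. This proves \eqref{expand}.

Put $p_{x^j}=0$ when $x^j$ is undefined, and let $S=r\sum p_x\min(p_x,\theta)$. Apply \eqref{expand} to $\mathcal Y=\{x:p_x>t\}$, multiply by $\min(t,\theta)$ and integrate over $t>0$. This gives
$$S/100\le\sum_{x,j}\min(p_x,\theta)\,(p_x-p_{x^j})_+.$$
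The pairs with $j\in B(x)\cup\{i\}$ contribute at most $(bD+1)\theta$. For the others, $(p_x-p_{x^j})_+\le|\delta_{ij}(x[j])|+e(x,j)$. Here $e(x,j)$ is the mass of the labels $y\in\Sigma_j$ with $y[i]=x[j]$ and $i\in B(y)$. For fixed $i,j$ these $x$ have distinct restrictions $x[j]$, so $\sum e(x,j)\le bD$ and $\sum\delta_{ij}(x[j])^2\le2\mathcal D(p)$. By Cauchy--Schwarz, $S/100\le\sqrt{2S\,\mathcal D(p)}+3bD\theta$, and the theorem follows.
\end{proof}

\section{Inapproximability of MAX-VOL}
\subsection{The Basic Gadget}
Let $\gamma=r^{-19}$ and $h=N/\gamma^2$. For each possible restriction $\omega=x[j]$ choose a random word $\chi_\omega\in\{\pm1\}^h$. By Hoeffding's inequality, with probability $1-o(1)$ we have $|\langle\chi_\omega,\chi_{\omega'}\rangle|\le\gamma h$ for all $\omega\ne\omega'$, which we assume. Let $\Omega=\binom{[r]}2\times[h]\times\{\pm1\}$, and for $x\in\Sigma_i$ let
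$$S_x=\big\{\big(\{i,j\},\,a,\,\sgn(j-i)\chi_{x[j]}(a)\big):\ j\ne i,\ a\in[h]\big\}.$$
Then $|S_x|=|\Omega|/r$, and consistent labels give disjoint sets. Put $W_{xy}=r^2|S_x\cap S_y|/|\Omega|$. For a distribution $p$ on $\Sigma$ define
$$\lambda(p)=\sum_{x,y}p_xp_yW_{xy}-1,\qquad W(p)=\sum_{x\ne y}p_xp_yW_{xy}=1+\lambda(p)-r\sum_xp_x^2.$$
Thus $\lambda(p)$ is the variance of the function $r\sum p_x1_{S_x}$ on $\Omega$.

\begin{lem}\label{gadget}
There is an absolute constant $0<c<1/20$ such that the following hold whenever $\varphi$ is unsatisfiable and $p$ is supported on at most $r^{2L}$ labels.
\begin{enumerate}
\item[(a)] If $p_x\le1/N$ for all $x$, then $W(p)\ge1/30$.
\item[(b)] Call $x$ \emph{light} if $p_x\le r^{-8}$. The other labels split into \emph{exceptional} labels, of total mass at most $N/r$, and a set $H$ of \emph{heavy} labels with
$$(\lambda(p)-r^{-17})_+\ge10c\,r\sum_{x\in H}p_x^2.$$
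\end{enumerate}
\end{lem}

\begin{proof}
(a) Inconsistent labels of different vertices have $W_{xy}\ge0.4$, and labels of the same vertex have $W_{xy}\ge0.4r$. If $p(\Sigma_i)\le1/(12D)$ for all $i$, then Theorem \ref{lc} gives $W(p)\ge0.4(0.1-1/N)$. Otherwise some $p(\Sigma_i)$ is at least $2/N$, and the distinct pairs in $\Sigma_i$ contribute at least $0.4r\cdot2/N^2>1$.

(b) At the point $(\{i,j\},a,\sigma)$ with $i<j$, the part of $r\sum p_x1_{S_x}$ that is odd in $\sigma$ equals $\frac{r\sigma}2\sum_\omega\delta_{ij}(\omega)\chi_\omega(a)$. Since $\sum_\omega|\delta_{ij}(\omega)|\le1$, we get $\lambda(p)\ge\mathcal D(p)/2-r^2\gamma$. Apply Theorem \ref{weighted} with $\theta=(\lambda(p)+r^{-17})/(bD)$, and call a non-light label exceptional if $p_x>\theta$. The exceptional mass is $O(bD/r)\le N/r$, and $r\sum_Hp_x^2=O(\lambda(p)+r^{-17})$. If $H$ is nonempty, the left side is at least $r^{-15}$. Then $\lambda(p)\ge3r^{-17}$, which gives (b).
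\end{proof}

\subsection{The Reduction}
We substitute the gadget into itself $L$ times, with a random rotation at each substitution. Let $d_j=r^{100+j}|\Omega|$, and let $\V_0$ be the standard basis of $\R^{d_0}$. For $j\ge1$, divide the coordinates of $\R^{d_j}$ into equal blocks indexed by $\Omega$. Let $U_x$ be the coordinate subspace given by $S_x$; it has dimension $d_{j-1}$. Choose independent uniformly random linear isometries $O_x:\R^{d_{j-1}}\to U_x$, afresh for each $j$, and let
$$\V_j=\bigcup_{x\in\Sigma}O_x\V_{j-1}.$$
The MAX-VOL instance has the unit vectors of $\V_L$ as its columns, and $m=k=d_L$. Note that
$$e^L\le k\le r^{2L},\qquad \ln n=\ln(d_0|\Sigma|^L)=O(N^{0.69}\log^2N).$$

\subsection{Analysis}
Completeness is immediate.

\begin{thm}\label{complete}
If $\varphi$ is satisfiable, then $\V_L$ contains $k$ vectors of volume $1$.
\end{thm}

\begin{proof}
The subspaces of $r$ pairwise consistent labels are mutually orthogonal. So an orthonormal basis in $\V_{j-1}$ yields one in $\V_j$.
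\end{proof}

The idea behind soundness is as follows. A selection from $\V_j$ consists of selections from rotated copies of $\V_{j-1}$. Up to a small error, its advantage is at most the sum of their advantages, minus a penalty for covering the coordinates unevenly. We first prove two coarse bounds on the advantage. They imply that the penalty cancels the entire advantage of every heavy copy. The other copies contribute so little that only the error at the top level survives.

\begin{thm}\label{sound}
If $\varphi$ is unsatisfiable, then with probability $1-o(1)$ every set $C$ of $k$ vectors in $\V_L$ has $F(C)\le3r^{31}\sqrt k$.
\end{thm}

\begin{proof}
It suffices to consider nonempty linearly independent sets, at every level. At level $j$ write $d=d_j$ and $d'=d_{j-1}=d/r$. For $C\subseteq\V_j$ write $C=\bigcup_xO_xC_x$ with $C_x\subseteq\V_{j-1}$, and put
$$s=|C|,\qquad s_x=|C_x|,\qquad p_x=s_x/s,\qquad\lambda=\lambda(p).$$
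The support of $p$ has size at most $k$, so Lemma \ref{gadget} applies.

\begin{lem}\label{level}
With probability $1-o(1)$, for all $j\ge1$ and all $C\subseteq\V_j$,
\begin{align}
F(C)&\le\sum_xF(C_x)-\frac{\lambda s^2}{10d}+r\sqrt d,\label{dense}\\
F(C)&\le\sum_xF(C_x)-\frac{s^2}{2d}\Big(\lambda-\frac{3r^2s}d\Big)_++\frac{r^2s^{3/2}}d\qquad\text{if }s\le d'/2.\label{sparse}
\end{align}
\end{lem}

\begin{proof}
Condition on $\V_{j-1}$ and fix the sets $C_x$. There are at most $e^{Ns}$ choices of total size $s$. So it is enough to prove each inequality with failure probability at most $e^{-2Ns}$.

The spans of the $O_xC_x$ are independent uniform $s_x$-dimensional subspaces of the $U_x$. Let $\Delta$ be the squared volume of a union of orthonormal bases of these spans. Then $\Vol(C)^2=\Delta\prod\Vol(C_x)^2$, that is,
\begin{equation}\label{split}
F(C)-\sum_xF(C_x)=\ln\Delta+\phi(s,d)-\sum_x\phi(s_x,d').
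\end{equation}
The law of $\Delta$ depends only on the $s_x$, so we may generate the spans from independent random vectors. Assign labels $x(1),\dots,x(s)$, using each $x$ exactly $s_x$ times. Let $\rho_i$ be the projection onto $U_{x(i)}$ divided by $d'$, and let $\bar\rho$ be the average of $\rho_1,\dots,\rho_s$. Then $\tr\rho_i=1$ and $\|\bar\rho\|_F^2=(1+\lambda)/d$.

\medskip\noindent\emph{Proof of \eqref{dense}.}
Put $\rho_i=I/d$ for $s<i\le d$, and let $g_1,\dots,g_d$ be independent centered Gaussians with covariances $\rho_i$. Their squared volume is $\Delta$ times a product of $d$ scaled chi-square variables, and these $d+1$ factors are independent. A chi-square variable is at least its mean with probability at least $1/4$. So on an event of probability at least $4^{-d}$, independent of $\Delta$, the quantity \eqref{split} is at most $\ln\Vol(g_1,\dots,g_d)^2+\phi(d,d)$.

The diagonal matrix $M=\sum_{i\le d}\rho_i$ has trace $d$, and $\|M-I\|_F^2=\lambda s^2/d$. The subspaces of one vertex together occupy at most $2d'$ coordinates. So we may assume $\sum_{x\in\Sigma_i}s_x\le2d'$ for all $i$, as otherwise $C$ is dependent. Each coordinate belongs to two vertices, so $M\preceq5I$. Let $M'$ be the diagonal matrix with entries $\max(M_{aa},e^{-2})$. On $[0,5]$ we have $\ln\max(z,e^{-2})\le z-1-(z-1)^2/10$. Hence
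$$\ln\det M'\le-\lambda s^2/(10d).$$
The vectors $u_i=M'^{-1/2}g_i$ have covariances $\rho_i'$ with $\sum\rho'_i\preceq I$, $\|\rho_i'\|\le e^2/d'$ and $\|\rho_i'\|_F^2\le e^4/d'$. We bound their volume, and may assume that it is nonzero.

Let $\tau=10Nd$. For $J\subset[d]$ of size $t=d-q$, put $Z_J=\sum_{i\notin J}\|\Pi_Ju_i\|^2$ and $\mu_J=\tr(\Pi_J\sum_{i\notin J}\rho'_i)$. Apply \eqref{gauss} conditionally on the vectors in $J$. Except with probability $2^de^{-\tau}$, every $J$ satisfies $\sqrt{Z_J}\le\sqrt{\mu_J}+O(\sqrt{\tau/d'})$. Since $\Pi_J$ has rank $q$,
$$\E_t\mu_J\le\frac{q^2}d+\sqrt q\;\E_t\Big\|\sum_{i\notin J}\rho_i'-\frac qd\sum_i\rho'_i\Big\|_F\le\frac{q^2}d+\frac{e^2q}{\sqrt{d'}},$$
by the variance bound for sampling without replacement. Minkowski's inequality now gives $\E_tZ_J\le\frac{q^2}d(1+O(\sqrt{r\tau}/q))^2$. By Lemma \ref{avg}(a),
$$\ln\Vol(u_1,\dots,u_d)^2\le\sum_{q=1}^d\Big(\ln\frac qd+O\Big(\frac{\sqrt{r\tau}}q\Big)\Big)\le-\phi(d,d)+r\sqrt d.$$
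Adding $\ln\det M'$, we see that \eqref{dense} fails with probability at most $8^de^{-\tau}$.

\medskip\noindent\emph{Proof of \eqref{sparse}.}
Now let $u_1,\dots,u_s$ be independent, with $u_i$ a uniform unit vector of $U_{x(i)}$. Their squared volume is $\Delta\Theta$. Here $\Theta\le1$ is independent of $\Delta$, and has mean $\exp(-\sum\phi(s_x,d'))\ge e^{-s}$. So $\Theta\ge(1-1/d)\E\Theta$ with probability at least $e^{-s}/d$. On that event, \eqref{split} is at most $\ln\Vol(u_1,\dots,u_s)^2+\phi(s,d)+2/d$.

Let $\tau=10Ns$. Fix $J$ of size $t=s-q$ and condition on its vectors. For $i\notin J$ we have $1/2\le\tr\Pi_J\rho_i\le1$. The matrix $\sigma_i=\Pi_J\rho_i\Pi_J/\tr\Pi_J\rho_i$ has trace $1$ and norm at most $\theta=2/d'$. The $\hat u_i$ are independent, and $\hat u_i$ is distributed as $g/\|g\|$ for a Gaussian $g$ with covariance $\sigma_i$. For nonzero $B\succeq0$ and $a>0$ we have
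\begin{equation}\label{tail}
\Pr\big[\hat u_i^TB\hat u_i<\tr B\sigma_i-a\theta\|B\|_F\big]\le2e^{-a^2/64}.
\end{equation}
Indeed, let $\mu=\tr B\sigma_i\le\sqrt\theta\|B\|_F$ and $\eta=a\theta\|B\|_F$; we may assume $\eta\le\mu$. The event forces $g^TBg<\mu-\eta/2$ or $\|g\|^2>1+\eta/(2\mu)$. By \eqref{gauss}, these have probabilities at most $e^{-a^2/16}$ and $e^{-a^2/64}$.

Let each $B_i\succeq0$ be determined by the vectors that precede $\hat u_i$. By \eqref{tail}, the variable $\xi_i=(\tr B_i\sigma_i-\hat u_i^TB_i\hat u_i)_+/(\theta\|B_i\|_F)$, taken to be $0$ if $B_i=0$, satisfies $\E e^{\xi_i^2/128}\le3$ given the past. So except with probability $e^{-\tau}$ we have $\sum\xi_i^2=O(\tau)$, and hence
$$\sum_i\hat u_i^TB_i\hat u_i\ge\sum_i\tr B_i\sigma_i-O\big(\theta\sqrt{q\tau}\,\max_i\|B_i\|_F\big).$$
All indices here are outside $J$. Use this first with $B_i=\sum_{l<i}\hat u_l\hat u_l^T$, for which $\|B_i\|_F^2\le q+\Phi_J$. Then use it with $B_i=\sum_{l>i}\sigma_l$, for which $\|B_i\|_F^2\le q^2\theta\le q$. If $\Phi_J\le q$, these two bounds and $\sum\|\sigma_i\|_F^2\le q\theta$ give
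$$\Phi_J\ge\Big\|\sum_{i\notin J}\sigma_i\Big\|_F^2-O(\theta q\sqrt\tau).$$
If $\Phi_J>q$ this holds trivially, because $\|\sum\sigma_i\|_F^2\le q$.

The matrix $\sum\sigma_i$ has trace $q$ and rank at most $d-t$, so $\|\sum\sigma_i\|_F^2\ge q^2/(d-t)$. Also $\sum\sigma_i\succeq\Pi_JS\Pi_J$, where $S=\sum_{i\notin J}\rho_i$. Hence $\|\sum\sigma_i\|_F^2\ge\|S\|_F^2-2t\|S\|^2$. We have $\|S\|\le q/d'$ and $\E_t\|S\|_F^2\ge q^2(1+\lambda)/d$. Together these bounds give
$$\E_t\Big\|\sum_{i\notin J}\sigma_i\Big\|_F^2\ge q^2\Big(\frac1{d-t}+\Big(\frac\lambda d-\frac{3s}{d'^2}\Big)_+\Big).$$
By Lemma \ref{avg}(b) and the last bound in \eqref{phi}, except with probability $2^{s+1}e^{-\tau}$,
$$\ln\Vol(u_1,\dots,u_s)^2+\phi(s,d)\le-\frac{s^2}{2d}\Big(\lambda-\frac{3r^2s}d\Big)_++O\Big(\frac{rs\sqrt\tau}d\Big).$$
So \eqref{sparse} fails with probability at most $2^{s+1}de^{s-\tau}$.
\end{proof}

Assume from now on that the conclusion of Lemma \ref{level} holds. Use \eqref{sparse} when $s\le r^{-20}d$, and \eqref{dense} otherwise. With Lemma \ref{gadget}(b), this gives for every $C$
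\begin{equation}\label{rec}
F(C)\le\sum_xF(C_x)-c\sum_{x\in H}\frac{s_x^2}{d'}+\frac{r^{31}s^{3/2}}d.
\end{equation}

\begin{clm}\label{linear}
There is $j_0=O(\log N)$ such that $F(C)\le r^{-6}|C|$ for all $j\ge j_0$ and $C\subseteq\V_j$.
\end{clm}

\begin{proof}
Let $a_j\ge0$ be least such that $F(C)\le a_j|C|$ on $\V_j$; then $a_0\le1$. We have both $F(C_x)\le a_{j-1}s_x$ and $F(C_x)\le s_x^2/d'$. So a heavy label contributes at most $(1-c)a_{j-1}s_x$ to \eqref{rec}, and a light label at most $r^{-7}s_x$. The exceptional labels contribute at most $a_{j-1}sN/r$ in total. Since $d\ge r^{100}$, we get $a_j\le(1-c/2)a_{j-1}+2r^{-7}$.
\end{proof}

Say that $\V_j$ has property $P(\epsilon,K)$ if $\ell(C)\ge\epsilon s^2/(2d)$ whenever $s\ge K$.

\begin{clm}\label{energy}
$\V_j$ has property $P(1-c,K_j)$ with $K_j=N^jr^{O(\log N)}$.
\end{clm}

\begin{proof}
Let $j>j_0$ and $s\ge d_0$. If $s\ge r^{-3}d$, Claim \ref{linear} and \eqref{phi} give $\ell(C)\ge(1-o(1))s^2/(2d)$, which suffices for both steps below. Otherwise \eqref{sparse} and \eqref{phi} give
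\begin{equation}\label{loss}
\ell(C)\ge\sum_x\ell(C_x)+\frac{s^2}{2d}\big(W(p)-o(1)\big).
\end{equation}
In the following two steps $K\ge d_0$.

First, if $\V_{j-1}$ has $P(1/40,K)$, then $\V_j$ has $P(1/40,NK)$. If all $p_x\le1/N$, this follows from \eqref{loss} and Lemma \ref{gadget}(a). Otherwise some $s_x\ge s/N\ge K$, and
$$\ell(C)\ge\ell(C_x)\ge\frac1{40}\cdot\frac r{N^2}\cdot\frac{s^2}{2d}.$$
Since $\V_{j_0}$ has $P(1/40,2d_{j_0})$ vacuously, $\V_j$ has $P(1/40,2d_{j_0}N^j)$ for all $j\ge j_0$.

Second, if $\V_{j-1}$ has $P(\epsilon,K)$ with $\epsilon\ge1/40$, then $\V_j$ has $P(\min(1-c,(1+c)\epsilon),r^8K)$. Let $s\ge r^8K$ and $z=r\sum_Hp_x^2$. Every heavy label has $s_x\ge K$, and the other labels satisfy $r\sum p_x^2\le N^2/r+r^{-7}$. Thus $W(p)\ge(1-(1-10c)z)_+-o(1)$ by Lemma \ref{gadget}(b). Now \eqref{loss} gives
$$\frac{2d\,\ell(C)}{s^2}\ge\epsilon z+(1-(1-10c)z)_+-o(1)\ge\min\Big(1,\frac\epsilon{1-10c}\Big)-o(1).$$

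A constant number $j_1$ of applications of the second step raises $1/40$ to $1-c$. Starting from level $j-j_1$ proves the claim for $j\ge j_0+j_1$. For smaller $j$ it is vacuous, as we can take $K_j>d_j$.
\end{proof}

Let $G_j\ge0$ be least such that $F(C)\le G_j\sqrt d\,(s/d)^{5/4}$ on $\V_j$. By \eqref{phi}, $G_j\le\sqrt{d_j}$. We show that for $j\ge L/4$,
\begin{equation}\label{final}
G_j\le N^{-3}G_{j-1}+r^{31}.
\end{equation}
For these $j$ we have $j>j_0$ and $r^8K_{j-1}\le d^{1/3}$. If $s\le d^{1/3}$, then $F(C)\le s^2/d\le\sqrt d\,(s/d)^{5/4}$. So assume $s>d^{1/3}$.

Every heavy label now has $s_x\ge K_{j-1}$, and satisfies $F(C_x)\le cs_x^2/d'$. For $s_x\le cd'$ this follows from Claim \ref{energy} and \eqref{phi}, and for $s_x>cd'$ from Claim \ref{linear}. So the heavy labels can be dropped from \eqref{rec}. The others contribute at most
$$G_{j-1}\sqrt{d/r}\,(s/d)^{5/4}\sum_{x\notin H}(rp_x)^{5/4}.$$
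In the last sum, the exceptional labels give at most $N^{5/4}$ and the light labels at most $r\cdot r^{-7/4}$. Since $\sqrt r=N^5$, this proves \eqref{final}.

At level $\lceil L/4\rceil$ we have $G_j\le N^{5L/4+O(1)}$. The remaining levels multiply this initial value by $N^{-9L/4+O(1)}$. Hence $G_L\le3r^{31}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hard}]
Since $N\le(\ln k)^{100}$, Theorems \ref{complete} and \ref{sound} show that with probability $1-o(1)$:
\begin{itemize}
\item if $\varphi$ is satisfiable, the optimum is $1$;
\item if $\varphi$ is not satisfiable, the optimum is at most $\exp(-k/2+\sqrt k\,\ln^{O(1)}k)$.
\end{itemize}
The isometries are obtained by orthonormalizing Gaussian matrices. Computing the entries to within $e^{-k}$ changes every $k\times k$ determinant by $O(k^2e^{-k})$, which does not affect the gap. If the rank is less than $k$, we reject $\varphi$ directly. The construction takes time $n^{O(1)}$. So a polynomial time algorithm with the stated ratio decides $\varphi$ in randomized time $n^{O(1)}\le2^{O(N^{0.7})}$.
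\end{proof}

\section{A Matching Algorithm}
Throughout this section $k$ is large. We begin with unit vectors in isotropic position. The algorithm picks part of the solution at random, and then computes a new design for the rest.

\begin{lem}\label{iso}
Let $\mu$ be a finitely supported distribution on unit vectors of $\R^k$ with $\E_{w\sim\mu}ww^T=I/k$. For some $\alpha\in\{1/k,2/k,\dots,1\}$, the output $C$ of Algorithm \ref{resolve} satisfies $\E F(C)\ge\sqrt k/\ln^{O(1)}k$.
\end{lem}

\begin{algorithm}[htb]
\caption{Sample and re-solve}\label{resolve}
\begin{algorithmic}[1]
\STATE Let $t=3\lfloor k/6\rfloor$. Obtain $v_1,\dots,v_t$ by drawing repeatedly from $\mu$. Accept each draw with probability equal to its squared distance from the span of those already accepted.
\STATE Choose independent uniform signs $y_1,\dots,y_t$.
\STATE Sample $S\subseteq\{v_i:y_i=1\}$ with probability proportional to $\alpha^{|S|}\Vol(S)^2$.
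\STATE Project the support of $\mu$ onto $S^\perp$. Complete $S$ to a set $C$ of $k$ vectors by Theorem \ref{nik}(c) and (a).
\end{algorithmic}
\end{algorithm}

Step 3 samples a determinantal point process, which takes polynomial time \cite{KTa}.

\begin{proof}
After $j$ acceptances, a draw is accepted with probability $1-j/k$. Hence the $v_i$ are exchangeable, and any fixed sublist has density $e^F$ with respect to independent draws from $\mu$. For sublists of length at most four this density is at most $2$. Except with probability $e^{-\Omega(k)}$, Step 1 uses at most $2k$ draws. By the matrix Chernoff bound \cite{Tropp}, the sum of $ww^T$ over $2k$ draws has norm above $a\ge2$ with probability at most $k(2e/a)^a$. So $V=\sum v_iv_i^T$ satisfies
\begin{equation}\label{norm}
\Pr\big[\|V\|>\ln^2k\big]\le k^{-\omega(1)}.
\end{equation}

Let $\bar F_s$ be the average of $F$ over the $s$-subsets of $\{v_i:y_i=1\}$, or $0$ if there are none. The density formula and Jensen's inequality give $\E e^{-\bar F_s}\le1$. Given its size, $S$ is drawn with probability proportional to $e^{F(S)}$, and this weighting can only increase the mean of $F$. Thus
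\begin{equation}\label{base}
\E F(S)\ge\E\min_s\bar F_s\ge-\ln k.
\end{equation}

Let $\Pi$ project onto $S^\perp$, and put $Y=\sum\frac{1+y_i}2v_iv_i^T$. By Cauchy--Binet, for every vector $u$,
$$\sum_S\alpha^{|S|}\Vol(S)^2\,u^T\Pi u=\det(I+\alpha Y+uu^T)-\det(I+\alpha Y).$$
This gives the known identity $\E[\Pi\mid v,y]=R$, where $R=(I+\alpha Y)^{-1}$ (see \cite{DKM}).

For a function $\xi$ on the support of $\mu$ put $X_\xi=k\E_w\xi(w)ww^T$. If $|\xi|\le1/2$, then $\|X_\xi\|\le1/2$, and the design proportional to $(1+\xi)\mu$ is a candidate in Step 4. Since $z-z^2\le\ln(1+z)\le z$ for $|z|\le1/2$,
\begin{equation}\label{gain}
F(C)\ge F(S)+\tr\Pi X_\xi-\|X_\xi\|_F^2-\tfrac1k\tr\Pi\,\tr X_\xi-1.
\end{equation}
It remains to find a good $\xi$. Write $G_{uv}=\langle u,v\rangle$, with the subscript $i$ standing for $v_i$. Let $\beta=k^2\E_{u,v\sim\mu}G_{uv}^4$ and $\Gamma=\max(\beta,\sqrt k)$.

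\begin{clm}\label{test}
For some $q\in\{1,2,3\}$ there is a function $\xi(w)=\sum_{|J|=q}\xi_J(w)\prod_{i\in J}y_i$, with coefficients depending on the $v_i$, such that
$$\sum_J\xi_J(w)^2\le\|V\|^2\ \text{ for all }w,\qquad\E\|X_\xi\|_F^2\le\beta,\qquad\E\tr X_\xi Y^q=\Omega(\Gamma).$$
\end{clm}

\begin{proof}
Let $\epsilon>0$ be a small constant. If $\beta\ge\epsilon\sqrt k$, take $q=1$ and $\xi_i(w)=G_{wi}^2$. The first property is clear. Also $\|X_\xi\|_F^2=k^2\E_{w,w'}\xi(w)\xi(w')G_{ww'}^2\le k\E_w\xi(w)^2$, which has mean $t\beta/k$. Finally, $\E\tr X_\xi Y=t\beta/(2k)$.

Now let $\beta<\epsilon\sqrt k$. Split $[t]$ into three equal parts, and let $i,j,l$ range over the first, second and third part. Put
$$H_{uv}=k\E_wG_{wu}^2G_{wv}^2,\qquad b_{il}=\Big(\sum_jG_{ij}^2G_{jl}^2\Big)^{1/2}.$$
We consider two candidates, with $q=2$ and $q=3$:
$$\xi_{il}(w)=G_{wi}G_{wl}\sgn G_{il},\qquad
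\xi_{ijl}(w)=\begin{cases}G_{wi}G_{wl}G_{ij}G_{jl}/b_{il}&\text{if }|G_{il}|<b_{il},\\0&\text{otherwise.}\end{cases}$$
Both satisfy $\sum_J\xi_J(w)^2\le\sum_{i,l}G_{wi}^2G_{wl}^2\le\|V\|^2$. By the density bound, both satisfy
$$\E\|X_\xi\|_F^2\le\sum_{i,l}\E\|k\E_wG_{wi}G_{wl}ww^T\|_F^2\le2(t/3)^2\,\E G_{ww'}^4\le\beta.$$

The first candidate has $\E\tr X_\xi Y^2=\Lambda/2$, where $\Lambda=\E\sum_{i,l}|G_{il}|H_{il}$. For the second,
$$4\,\E\tr X_\xi Y^3=\E\sum_{i,j,l}k\E_w\,\xi_{ijl}(w)\big(G_{wi}G_{ij}G_{jl}G_{lw}+G_{wj}G_{ji}G_{il}G_{lw}+G_{wj}G_{jl}G_{li}G_{iw}\big).$$
The first of the three terms contributes at least $\E\sum H_{il}b_{il}-\Lambda$. In the second, the integrand is at most $|G_{wj}|\cdot|G_{wi}|G_{ij}^2\cdot|G_{jl}|G_{lw}^2$ in absolute value. Pass to independent draws. By Cauchy--Schwarz, averaging over $v_i$ and over $v_l$ each gives a factor of at most $\sqrt{H_{wj}}/k$. So the second term is $O(k^2\E_{u,v}|G_{uv}|H_{uv})$, and by symmetry so is the third.

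A pair $(v_i,v_l)$ has density at least $1-G_{il}^2$. Also, $G_{uv}^2G_{vw}^2\le(G_{uv}^4+G_{vw}^4)/2$ implies $k^2\E G_{uv}^2H_{uv}\le\beta$. Hence $k^2\E|G_{uv}|H_{uv}\le O(\Lambda)+\beta$, and
$$4\,\E\tr X_\xi Y^3\ge\E\sum_{i,l}H_{il}b_{il}-O(\Lambda+\beta).$$
So for small $\epsilon$ one of the candidates works, provided that $\E\sum H_{il}b_{il}=\Omega(\sqrt k)$ with an absolute constant.

To prove this, let $\tilde G_{uv}$ equal $G_{uv}$ if $G_{uv}^2\le k^{-1/2}$, and $0$ otherwise. Define $\tilde H$ from $\tilde G$ as $H$ was defined from $G$, so that $\tilde H\le k^{-1/2}$. We have $\E\tilde G_{uv}^2\ge1/k-\beta k^{-3/2}\ge1/(2k)$, and so $\E\tilde H_{uv}\ge1/(4k)$ by Jensen's inequality. Call a pair \emph{typical} if $G_{uv}^2\le1/2$ and $\tilde H_{uv}\ge1/(16k)$. Since $\Pr[G_{uv}^2>1/2]\le2/k$, typical pairs contribute at least $1/(8k)$ to $\E\tilde H_{uv}$. On them, $(v_i,v_l)$ has density at least $1/2$.

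Condition on a typical $(v_i,v_l)$, and let $Z=\sum_j\tilde G_{ij}^2\tilde G_{jl}^2\le b_{il}^2$. Each term is at most $1/k$. Where a term is nonzero, $v_j$ has conditional density at least $1/2$. Any one or two of the $v_j$ have conditional density at most $2$. Thus $\E Z=\Theta(\tilde H_{il})$ and $\E Z^2=O(\tilde H_{il}/k+\tilde H_{il}^2)=O(\tilde H_{il}^2)$. By the Paley--Zygmund inequality, $\E b_{il}=\Omega(k^{-1/2})$. Summing over the $\Theta(k^2)$ pairs proves the bound.
\end{proof}

Take this $\xi$, write $X=X_\xi$, and let $\psi(\alpha)=\E\tr XR$. All quantities below are bounded by a power of $k$, so events of probability $k^{-\omega(1)}$ are negligible. On the interval $I=[0,1/(2\ln^2k)]$, use \eqref{norm} to truncate the series $R=\sum_j(-\alpha Y)^j$. This shows that $\psi$ is within $1$ of a polynomial $P$ of degree $O(\log k)$, whose coefficient of $\alpha^q$ has absolute value $\Omega(\Gamma)$. Markov's inequality for polynomials states that $\max_I|P'|\le2(\deg P)^2|I|^{-1}\max_I|P|$. Applying it $q$ times gives $\max_I|P|\ge\Gamma/\ln^{O(1)}k$. Applying it once more shows that some positive multiple $\alpha$ of $1/k$ has $|\psi(\alpha)|\ge\Gamma/\ln^ak$, where $a\ge1$ is a constant.

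Let $\eta=\sgn(\psi(\alpha))/\ln^{a+5}k$, and use \eqref{gain} with $\eta\xi$ truncated to $[-1/2,1/2]$. A polynomial of degree at most three in random signs exceeds $z$ times its $L_2$ norm with probability $e^{-\Omega(z^{2/3})}$, for large $z$ \cite{OD}. So by \eqref{norm}, truncation occurs at any given $w$ with probability $k^{-\omega(1)}$, and is negligible.

Changing one sign changes $\tr R$ by at most $1$, so the variance of $\tr R$ over $y$ is at most $k$. Moreover $\E_yX=0$ and $(\tr X)^2\le k\|X\|_F^2$. Hence $|\E\tr R\,\tr X|\le k\sqrt\beta$. Now \eqref{base} and \eqref{gain} give
$$\E F(C)\ge|\eta|\,\Gamma/\ln^ak-\eta^2\Gamma-|\eta|\sqrt\Gamma-O(\log k)\ge\sqrt k/\ln^{O(1)}k.\qedhere$$
\end{proof}

Since $F(C)\le k$, a run attains half of this expectation with probability at least $1/k$. Trying every $\alpha$ polynomially many times therefore succeeds with high probability.

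\begin{lem}\label{square}
There is a constant $a$ such that, for $m=k$ and $g(k)=\sqrt k/\ln^ak$, one can find in randomized polynomial time $k$ columns of squared volume at least $e^{-k+g(k)}\max\det M$. The maximum is over all designs.
\end{lem}

\begin{proof}
Maximize $\ln\det M$ to within $n^{-10}$, and apply a linear map so that $M=I$. A column with $\|v_i\|^2<1-1/k$ has weight below $\eta=n^{-3}$. Otherwise, removing weight $\eta$ from it and rescaling would raise $\ln\det M$ by at least $\eta/k-\eta^2>n^{-10}$. Discard these columns. The remaining sum $M'$ satisfies $(1-n^{-2})I\preceq M'\preceq I$. Applying $M'^{-1/2}$ changes volumes by a bounded factor and shortens no column. Now apply Lemma \ref{iso} to the distribution giving $v_i/\|v_i\|$ the mass $z_i\|v_i\|^2/k$. Restoring the lengths multiplies the squared volume by at least $(1-1/k)^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
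Take the design of Theorem \ref{nik}(b), and put
$$U=\prod_{i\le k}\max(\lambda_i,\nu),\quad x_i=\min(1,\lambda_i/\nu),\quad\theta=\sum_{i>k}x_i=\sum_{i\le k}(1-x_i),\quad u=\Big\lfloor\frac{g(k)}{10\ln k}\Big\rfloor.$$
It suffices to find $k$ columns of squared volume at least $Ue^{-k+\Omega(u)}$.

Suppose $\theta\ge u/2$. Let $h$ eigenvalues exceed $\nu$, and put $j=\lfloor u/4\rfloor$. We have $k-h\ge\theta\ge2j$ and $\sum_{i>k+j}x_i\ge j$. So $(x_i)_{i>h}$ is majorized by the vector with $k-h-j$ entries $1$, then $2j$ entries $1/2$, then zeros. Elementary symmetric polynomials are Schur-concave, so
$$e_k(\lambda_1,\lambda_2,\dots)\ge U\,e_{k-h}\big((x_i)_{i>h}\big)\ge U\binom{2j}j2^{-j}=Ue^{\Omega(u)}.$$
Theorem \ref{nik}(a) finishes this case.

Suppose $\theta<u/2$, and let $k'=k-u$. Then $x_i\ge1/2$ for $i\le k'$, so $\prod_{i\le k'}x_i\ge e^{-2\theta}\ge e^{-u}$. Also $(k'/k)^{k'}\ge e^{-u}$. Project onto the top $k'$ eigenvectors of $M$ and apply Lemma \ref{square}. This gives $k'$ columns of squared volume at least $e^{-k'+g(k')-2u}\prod_{i\le k'}\max(\lambda_i,\nu)$. Add the last $u$ columns greedily. When $j<k$ columns have been chosen, the squared distances from their span, weighted by the design, sum to at least $\sum_{i>j}\lambda_i\ge\max(\lambda_{j+1},\nu)$. So the next squared distance is at least $\max(\lambda_{j+1},\nu)/k$. The final squared volume is at least $Ue^{-k+g(k')-2u-u\ln k}\ge Ue^{-k+g(k)/4}$.
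\end{proof}

\section{Discussion}
Passing to Gram matrices, the two theorems also give the threshold $\exp(-k+\widetilde\Theta(\sqrt k))$ for the largest $k\times k$ principal minor of a positive semidefinite matrix, under the same assumption.

Theorem \ref{hard} has a much stronger conclusion than Theorem \ref{old}, but it is not an NP-hardness result. The reduction is randomized and takes subexponential time, and its number of columns is quasi-polynomial in $k$ rather than linear. The running time comes from the long labels of Section 2, which we need in order to confine the exceptional labels to mass $N/r$. The main open problem is whether the same ratio is NP-hard.

We have not tried to optimize the powers of $\log k$, and the one in Theorem \ref{hard} is very large. Finding the correct power is also open.

\begin{thebibliography}{99}
\bibitem{BX} N. Bansal and Y. Xu. Efficient algorithms for subdeterminant maximization under partition matroids. arXiv:2609.18103, 2026.
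\bibitem{Barak} B. Barak et al. Beating the random assignment on constraint satisfaction problems of bounded degree. APPROX 2015.
\bibitem{BS} E. Ben-Sasson and M. Sudan. Short PCPs with polylog query complexity. SIAM J. Comput. 38, 2008.
\bibitem{CM09} A. \c{C}ivril and M. Magdon-Ismail. On selecting a maximum volume sub-matrix of a matrix and related problems. Theoret. Comput. Sci. 410, 2009.
\bibitem{CM13} A. \c{C}ivril and M. Magdon-Ismail. Exponential inapproximability of selecting a maximum volume sub-matrix. Algorithmica 65, 2013.
\bibitem{DKM} M. Derezi\'nski, R. Khanna and M. Mahoney. Improved guarantees and a multiple-descent curve for column subset selection and the Nystr\"om method. NeurIPS 2020.
\bibitem{DEFM} M. Di Summa, F. Eisenbrand, Y. Faenza and C. Moldenhauer. On largest volume simplices and sub-determinants. SODA 2015.
\bibitem{DM} I. Dinur and P. Manurangsi. ETH-hardness of approximating 2-CSPs and directed Steiner network. ITCS 2018.
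\bibitem{Feige} U. Feige. A threshold of $\ln n$ for approximating set cover. J. ACM 45, 1998.
\bibitem{GLRSW} V. Guruswami, B. Lin, X. Ren, Y. Sun and K. Wu. Almost optimal time lower bound for approximating parameterized Clique, CSP, and more, under ETH. arXiv:2404.08870.
\bibitem{KT} I. Kalev and A. Ta-Shma. Unbalanced expanders from multiplicity codes. RANDOM 2022.
\bibitem{Kou} I. Koutis. Parameterized complexity and improved inapproximability for computing the largest $j$-simplex in a V-polytope. Inform. Process. Lett. 100, 2006.
\bibitem{KTa} A. Kulesza and B. Taskar. Determinantal point processes for machine learning. Found. Trends Mach. Learn. 5, 2012.
\bibitem{LM} B. Laurent and P. Massart. Adaptive estimation of a quadratic functional by model selection. Ann. Statist. 28, 2000.
\bibitem{MIT} MIT Hardness Group, J. Brunner, E. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li and J. Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.
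\bibitem{Nik} A. Nikolov. Randomized rounding for the largest simplex problem. STOC 2015.
\bibitem{OD} R. O'Donnell. Analysis of Boolean Functions, Chapter 9. Cambridge University Press, 2014.
\bibitem{Ohs} N. Ohsaka. Some inapproximability results of MAP inference and exponentiated determinantal point processes. J. Artificial Intelligence Res. 73, 2022.
\bibitem{RS} R. Raz and S. Safra. A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP. STOC 1997.
\bibitem{SV} Y. Sun and J. Vondr\'ak. Determinant maximization subject to a partition matroid constraint via stable distributions. arXiv:2609.17407, 2026.
\bibitem{Tropp} J. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math. 12, 2012.
\end{thebibliography}

\end{document}
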